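\documentclass[11pt, a4paper]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\Ken}{\mathcal{K}_e^n}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\dcura}{\widetilde{\mathrm{C}}}
\newcommand{\ncura}{\overline{\mathrm{C}}}
\newcommand{\diff}{\,\mathrm{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\GL}{GL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Concentration patterns and the even dual Minkowski problem]{A characterization of the concentration patterns that force solvability of the even dual Minkowski problem}
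\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{dual curvature measure, dual Minkowski problem, subspace concentration, subspace arrangement, $h$-cobordism, undecidability.}
\subjclass[2020]{52A40, 52A38, 52C35, 57R80}

\begin{abstract}
For $q>n$, consider the minimal subspaces $L$ on which an even probability measure on $\Sph^{n-1}$ has mass at least $\dim L/q$. Excluding borderline masses, we show that an arrangement of such subspaces guarantees a solution of the even dual Minkowski problem if and only if an associated simplicial complex is not contractible. Here we assume that $n\leq 3$, or that $n\neq 5,6$ and no member of the arrangement is two-dimensional. It follows that in each dimension $n\geq 12$ no algorithm can decide which arrangements guarantee a solution.
\end{abstract}
\maketitle

\section{Introduction}
Throughout, $n\geq2$, and $\Ken$ is the class of origin-symmetric compact convex subsets of $\R^n$ with non-empty interior. The symbols $B_n$, $\Sph^{n-1}$, $\HH^k$ and $\vol$ stand for the Euclidean unit ball, the unit sphere, Hausdorff measure and volume. A linear subspace $L$ is called proper if $1\leq\dim L\leq n-1$. Unless stated otherwise, a measure $\mu$ on $\Sph^{n-1}$ is a non-zero, finite Borel measure. We abbreviate $|\mu|=\mu(\Sph^{n-1})$ and $\mu(L)=\mu(\Sph^{n-1}\cap L)$. For $S\in\GL(n)$, the image of $\mu$ under $u\mapsto Su/|Su|$ is denoted by $S_*\mu$.

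The dual curvature measures were discovered by Huang, Lutwak, Yang and Zhang \cite{HLYZ} as the differentials of the dual quermassintegrals. For $K\in\Ken$ and $q\in\R$ they are given by
\[
\dcura_q(K,\eta)=\frac1n\int_{\nu_K^{-1}(\eta)}\ip{x}{\nu_K(x)}\,|x|^{q-n}\diff\HH^{n-1}(x),
\]
where $\nu_K$ is the Gauss map of $\partial K$. The symmetric case of the characterization problem posed in \cite{HLYZ} reads as follows.

\smallskip
\begin{center}
\begin{minipage}{0.92\textwidth}
{\em The even dual Minkowski problem.} Let $q\in\R$. Which even measures $\mu$ on $\Sph^{n-1}$ are of the form $\dcura_q(K,\cdot)$ with $K\in\Ken$?
\end{minipage}
\end{center}
\smallskip

For $q\leq n$ the answer is known. Negative $q$ were treated by Zhao \cite{Zhao17}, and $q=0$ is Aleksandrov's problem. For $0<q\leq n$ solvability depends only on the masses of subspaces. At $q=n$, where $\dcura_n(K,\cdot)$ is the cone-volume measure, this is a theorem of B\"or\"oczky, Lutwak, Yang and Zhang.

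\begin{theorem}[\cite{BLYZ}]\label{thm:BLYZ}
An even measure $\mu$ equals $\dcura_n(K,\cdot)$ for some $K\in\Ken$ exactly when $\mu(L)/|\mu|\leq\dim L/n$ for all proper subspaces $L$, with equality only if $\mu$ is concentrated on the union of $L$ and a complementary subspace.
\end{theorem}

For $0<q<n$ the corresponding condition is
\begin{equation}\label{eq:smi}
\frac{\mu(L)}{|\mu|}<\min\left\{\frac{\dim L}{q},1\right\}\quad\text{for all proper subspaces }L.
\end{equation}
Its necessity is due to B\"or\"oczky, Henk and Pollehn \cite{BHP}, and its sufficiency was established in \cite{HLYZ,Zhao18,BLYZZ}. Condition \eqref{eq:smi} is still sufficient for $q>n$, see B\"or\"oczky, Mui and Zhang \cite{BMZ}. But Henk and Pollehn found that dual curvature measures can then be much more concentrated, and they determined the optimal bound.

\begin{theorem}[\cite{HP}]\label{thm:HP}
Let $q\geq n+1$, or let $q>n=2$. If $\mu=\dcura_q(K,\cdot)$ with $K\in\Ken$, then
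\begin{equation}\label{eq:HP}
\frac{\mu(L)}{|\mu|}<\frac{q-n+\dim L}{q}\quad\text{for all proper subspaces }L.
\end{equation}
\end{theorem}

Eller and Henk \cite{EH} suggested that \eqref{eq:HP} should also be sufficient. Solutions are in general not unique in this range, as shown by Xiong and Yang \cite{XY}.

Here we ask which kinds of concentration beyond \eqref{eq:smi} guarantee a solution. The answer depends on the mutual position of the subspaces violating \eqref{eq:smi}. Let $q>n$. We call a proper subspace $L$ {\em heavy} if
\begin{equation}\label{eq:heavy}
\frac{\mu(L)}{|\mu|}\geq\frac{\dim L}{q}
\end{equation}
and $L$ is minimal among the proper subspaces with this property. The family $\LL_q(\mu)$ of heavy subspaces is finite. We say that $\mu$ is {\em critical} for $q$ if some heavy subspace gives equality in \eqref{eq:heavy}. For a given measure this happens only for a discrete set of indices $q$ (cf.~Lemma~\ref{lem:heavy}).

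A {\em pattern} is a finite family $\LL=\{L_1,\dots,L_N\}$ of proper subspaces of $\R^n$, none of which contains another. Every pattern occurs as $\LL_q(\mu)$ when $q$ is large. Concentration conditions do not distinguish $\mu$ from $S_*\mu$, and so we make the following definition. A pattern $\LL$ {\em forces solvability} if, for every $q>n$, every even, non-critical measure $\mu$ for which $\LL_q(\mu)$ is a $\GL(n)$-image of $\LL$ equals $\dcura_q(K,\cdot)$ for some $K\in\Ken$. In this language, the sufficiency of \eqref{eq:smi} says that the empty pattern forces solvability.

For $I\subseteq\{1,\dots,N\}$ put $L_I=\sum_{i\in I}L_i$, and let $\Delta(\LL)$ be the simplicial complex whose faces are the sets $I$ with $L_I\neq\R^n$. We identify it with its geometric realization, and the empty space is not contractible. The following characterization is the main theorem of the paper.

\begin{theorem}\label{thm:main}
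Let $\LL$ be a pattern in $\R^n$. Suppose that $n\leq3$, or that $n\neq5,6$ and $\LL$ has no member of dimension two. Then $\LL$ forces solvability if and only if $\Delta(\LL)$ is not contractible.
\end{theorem}

For instance, three generic subspaces of dimensions $3,4,4$ force solvability in $\R^9$, where the complex is a circle. They do not in $\R^8$, where it is a path. By a theorem of Novikov, contractibility cannot be recognized algorithmically. Thus, in contrast to the range $q\leq n$, the criterion cannot be replaced by any effectively checkable one.

\begin{corollary}\label{cor:undecidable}
Fix $n\geq12$. There is no algorithm which decides whether a given pattern of rational subspaces of $\R^n$ forces solvability.
\end{corollary}

The harder half of Theorem~\ref{thm:main} is to turn a contraction of $\Delta(\LL)$ into a measure for which there is no solution at all.

\begin{theorem}\label{thm:nonexistence}
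Let $\LL$ be a pattern in $\R^n$ such that $\Delta(\LL)$ is contractible. Suppose that the members of $\LL$ do not span $\R^n$, or that $n\geq7$ and none of them has dimension two. Then there is an even measure $\mu$ such that for every sufficiently large $q$
\begin{enumerate}
\item $\LL_q(\mu)=\LL$, and $\mu$ is non-critical and satisfies \eqref{eq:HP};
\item there is an $S\in\GL(n)$ with $S_*\mu\neq\dcura_q(K,\cdot)$ for all $K\in\Ken$.
\end{enumerate}
\end{theorem}

The idea of the proof is that, for large $q$ and suitable $S$, a solution would have to be a thin needle pointing towards a critical point of the logarithmic potential of $\mu$. This potential has poles along an arrangement of flats which is homotopy equivalent to $\Delta(\LL)$. Away from the poles it can be adjusted almost freely by changing the smooth part of $\mu$, and we cancel all its critical points by means of the $h$-cobordism theorem. This last step is the source of the restrictions on the dimensions, and we do not know whether they can be removed. They disappear after stabilization: for any pattern $\LL$, the pattern $\{L\oplus\R^5:L\in\LL\}$ in $\R^{n+5}$ has the same complex and is covered by Theorem~\ref{thm:main}.

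The other half holds in all dimensions.

\begin{theorem}\label{thm:existence}
Let $q>n$ and let $\mu$ be an even measure which is not critical for $q$. If $\Delta(\LL_q(\mu))$ is not contractible, then $\mu=\dcura_q(K,\cdot)$ for some $K\in\Ken$.
\end{theorem}

Its proof uses the functional of \cite{HLYZ}, which is unbounded as soon as such a measure has a heavy subspace. The scheme of comparing extreme level sets with a non-contractible model space is taken from the work of Djadli and Malchiodi \cite{DM} and of Carlotto and Malchiodi \cite{CM} on Liouville type equations. Topological methods have been applied to other Minkowski problems by Guang, Li and Wang \cite{GLW} and by Shan \cite{Shan}, and to the discrete dual Minkowski problem without symmetry by Monahan \cite{Monahan}. For earlier uses of undecidability in geometric variational problems, due to Nabutovsky and Weinberger, see \cite{Weinberger}.

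Critical measures have to be excluded in Theorem~\ref{thm:existence}. For $n=2$ we can list all exceptions.

\begin{theorem}\label{thm:plane}
Let $q>2$, and let $\mu$ be an even measure on $\Sph^1$ such that the number of lines $L$ with $\mu(L)\geq|\mu|/q$ is different from one. Then $\mu$ fails to be of the form $\dcura_q(K,\cdot)$, $K\in\mathcal K_e^2$, if and only if it is concentrated on two lines, one of which has mass exactly $|\mu|/q$.
\end{theorem}

We stress that Theorem~\ref{thm:main} characterizes patterns. An individual measure with a contractible complex may or may not admit a solution.

Section 2 collects notation and elementary facts. The obstruction for large $q$ is derived in Section 3, and measures to which it applies are constructed in Section 4. Section 5 contains a compactness lemma and the proof of Theorem~\ref{thm:nonexistence}. In Section 6 we prove Theorem~\ref{thm:existence} and deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:undecidable}. The last section is devoted to the plane.

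\section{Preliminaries}
Our reference for convex bodies is Schneider's book \cite{Schneider}. The support function of $K$ is $h_K$. The letters $c,C$ denote positive constants which may change from line to line, and we always write
\[
p=q-n>0.
\]
Since $\dcura_q(tK,\cdot)=t^q\dcura_q(K,\cdot)$, it is enough to consider probability measures and to solve the problem up to a positive factor.

We need the weighted measures of Lutwak, Yang and Zhang \cite{LYZ}, but with weights that may degenerate. For $K\in\Ken$ and a non-zero linear map $T\colon\R^n\to\R^n$ let $V=V_q(K,T)=\int_K|Tx|^p\diff x$, and define a measure on $\partial K$ by
\begin{equation}\label{eq:pi}
\diff\pi(x)=\frac{\ip{x}{\nu_K(x)}\,|Tx|^p}{qV}\diff\HH^{n-1}(x).
\end{equation}
Integration along rays gives
\begin{equation}\label{eq:cone}
\pi(\omega)=\frac1V\int_{[0,1]\cdot\omega}|Tx|^p\diff x
\end{equation}
for Borel sets $\omega\subseteq\partial K$, so $\pi$ is a probability measure. Let $\ncura_q(K,T)$ be its image under $\nu_K$. Then $\ncura_q(K,\Id)$ is the normalization of $\dcura_q(K,\cdot)$. The measure $\ncura_q(K,T)$ does not change when $K$ or $T$ is multiplied by a positive number, and by \eqref{eq:cone}
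\begin{equation}\label{eq:linear}
\ncura_q(SK,TS^{-1})=(S^{-t})_*\ncura_q(K,T),\qquad S\in\GL(n).
\end{equation}
It has the same null sets as the surface area measure of $K$, because $\HH^{n-1}(\partial K\cap\ker T)=0$. Moreover, it is weakly continuous as a function of $(K,T,q)$. This follows by dominated convergence from \eqref{eq:cone} in polar coordinates, since for $K_j\to K$ the normals at the boundary points in almost every direction converge.

\begin{lemma}\label{lem:heavy}
Let $\mu$ be a probability measure on $\Sph^{n-1}$. Then $\LL_q(\mu)$ is finite, and every bounded interval contains only finitely many $q$ for which $\mu$ is critical. If $\mu$ is not critical for $q$, then $q\mu(M)>\dim M$ for every non-zero sum $M$ of heavy subspaces.
\end{lemma}
\begin{proof}
If one of the first two claims fails, there are indices $q_j\to q$ and distinct subspaces $L_j\in\LL_{q_j}(\mu)$ of a common dimension $k$. Let $M$ be a maximal subspace, possibly $\{0\}$, which lies in infinitely many $L_j$, and keep only these $L_j$. A vector outside $M$ belongs to only finitely many of them, so $\mu(L_j)\to\mu(M)$. This is impossible, because $q_j\mu(L_j)\geq k$ and, by minimality, $q_j\mu(M)\leq k-1$.

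The function $f(M)=q\mu(M)-\dim M$ satisfies
\[
f(M+L)\geq f(M)+f(L)-f(M\cap L).
\]
If $\mu$ is not critical and $L\not\subseteq M$ is heavy, then $f(L)>0\geq f(M\cap L)$. The last claim follows by induction.
\end{proof}

Next we describe an affine model of $\Delta(\LL)$. Let $\LL=\{L_1,\dots,L_N\}$ be a non-empty pattern, and let $P_i$ and $P_I$ be the orthogonal projections onto $L_i$ and $L_I$. We call orthonormal coordinates {\em generic} if $e_n$ lies in none of the subspaces $L_I\neq\R^n$. In such coordinates put $m=n-1$ and
\[
A_i=\{y\in\R^m:(y,1)\perp L_i\},\qquad A_I=\bigcap_{i\in I}A_i,\qquad A=\bigcup_{i=1}^NA_i.
\]
Then $A_i$ is a flat of codimension $\dim L_i$, and $A_I\neq\emptyset$ if and only if $L_I\neq\R^n$. By the nerve theorem \cite{Bjorner}, $A$ is homotopy equivalent to $\Delta(\LL)$. We write
\[
d_i(y)=\dist(y,A_i),\qquad d(y)=\dist(y,A),
\]
and note that $c\,d_i(y)\leq|P_i(y,1)|\leq C\,d_i(y)$.

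\begin{lemma}\label{lem:lines}
If the one-dimensional members of $\LL$ span $\R^n$, then $\Delta(\LL)$ is not contractible.
\end{lemma}
\begin{proof}
Independent lines $L_1,\dots,L_n$ give $m+1$ hyperplanes in $\R^m$ with empty intersection, any $m$ of which meet in a single point. They bound a simplex. If $y\notin A$ is an interior point of this simplex, then its boundary is a sphere in $A$ which cannot be contracted in $\R^m\setminus\{y\}$.
\end{proof}

\section{An obstruction from the logarithmic potential}
In this section and the next we fix a non-empty pattern $\LL$ and generic coordinates. Put $L_0=\R^n$ and $P_0=\Id$. We call a measure {\em $\LL$-smooth} if it has the form
\[
\mu=\mu_0+\mu_1+\dots+\mu_N,
\]
where $\mu_i$ has a smooth, positive, even density on the sphere $\Sph^{n-1}\cap L_i$. Such measures satisfy
\begin{equation}\label{eq:smallball}
\mu_i\{u:|\ip{w}{u}|<t|P_iw|\}\leq Ct\qquad\text{for }w\in\R^n,\ t>0.
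\end{equation}
The logarithmic potential
\[
U_\mu(v)=\int_{\Sph^{n-1}}\log|\ip{v}{u}|\diff\mu(u)
\]
is smooth wherever all $P_iv$ are non-zero, since each $U_{\mu_i}$ is a spherical convolution of an integrable kernel with a smooth function. Let $T_0$ be the orthogonal projection onto $\lin e_n$.

\begin{proposition}\label{prop:obstruction}
Let $\mu$ be an $\LL$-smooth probability measure with
\begin{equation}\label{eq:gradient}
\inf_{y\in\R^m\setminus A}d(y)\,|\nabla_yU_\mu(y,1)|>0.
\end{equation}
If $q$ is sufficiently large, then $\mu\neq\ncura_q(K,T_0)$ for all $K\in\Ken$.
\end{proposition}
\begin{proof}
Suppose that $\mu=\ncura_q(K,T_0)$ and that $q$ is large. All constants, and all terms $o(1)$ as $q\to\infty$, will be controlled by $\mu$ alone. Scale $K$ so that $h_K(e_n)=1$, choose a point $v=(y,1)\in K$, and put
\[
\ell_i=|P_iv|,\qquad\ell=\min_{0\leq i\leq N}\ell_i,\qquad r=\min_{\Sph^{n-1}}h_K.
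\]
For $x\in\partial K$ we write $z=\ip{x}{e_n}$, $u=\nu_K(x)$ and $h=h_K(u)$. The $\mu_i$ are mutually singular, so the measure \eqref{eq:pi} splits as $\pi=\sum\pi_i$, where $\nu_K$ maps $\pi_i$ to $\mu_i$. The divergence theorem for the function $z|z|^p$ gives the Pohozaev type identity
\begin{equation}\label{eq:pohozaev}
\int\frac zh\,u\diff\pi=\frac{p+1}{q}\,e_n.
\end{equation}
We show that $\ell>0$ and that the left hand side is $\nabla U_\mu(v)+o(1)/\ell$. Since $\ell\geq c\,d(y)$, the first $m$ coordinates of \eqref{eq:pohozaev} then contradict \eqref{eq:gradient}.

\smallskip
{\em Step 1: the top of $K$.} The cap $K^+=K\cap\{z\geq1-1/q\}$ contains $(1-\frac1{2q})v+\frac1{2q}K$, and $z^p\geq1/4$ on it. Hence $cq^{-n}\vol(K)\leq V\leq\vol(K)$, and \eqref{eq:cone} gives
\begin{equation}\label{eq:tail}
\pi\{|z|\leq1-q^{-1/2}\}\leq Cq^ne^{-p/\sqrt q}.
\end{equation}
At least half of the surface area of $K^+$ lies on $\partial K$. Surface area is monotone under inclusion of convex bodies, and $\HH^{n-1}(\partial K)\geq\vol(K)/r$ because $K$ lies in a slab of width $2r$. Therefore
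\begin{equation}\label{eq:lower}
\int\frac{\diff\mu}{h}=\frac1{qV}\int_{\partial K}|z|^p\diff\HH^{n-1}\geq\frac{c}{q^nr}.
\end{equation}

\smallskip
{\em Step 2: the projections of $K$.} Let $x'\in K$ have last coordinate $z'\geq0$. Taking the inner product of \eqref{eq:pohozaev} with $x'$, we get
\begin{equation}\label{eq:key}
\int\left(1-\frac{z\ip{x'}{u}}{h}\right)\diff\pi\leq1-z'+\frac nq.
\end{equation}
The integrand is non-negative, as $|z|\leq1$ and $|\ip{x'}{u}|\leq h$. For $x'=v$ it follows that
\begin{equation}\label{eq:needle}
\int\left(1-\frac{|\ip{v}{u}|}{h}\right)\diff\mu\leq\frac nq.
\end{equation}
So $h\leq2|\ip vu|$ outside a set of $\mu$-measure at most $2n/q$. By \eqref{eq:smallball} there is thus a unit vector $u\in L_i$ with $c|P_ix'|\leq|\ip{x'}{u}|\leq h\leq2\ell_i$. Since $x'$ was arbitrary and $K=-K$,
\begin{equation}\label{eq:hupper}
h_K\leq C\ell_i\quad\text{on }\Sph^{n-1}\cap L_i.
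\end{equation}
In particular $\ell>0$, and so $y\notin A$.

The absolute difference of the integrands in \eqref{eq:key} for $x'$ and for $v$ is at most their sum. Hence
\[
\int\frac{|z|\,|\ip{x'-v}{u}|}{h}\diff\pi_i\leq1-z'+\frac{2n}q.
\]
By \eqref{eq:smallball} and \eqref{eq:tail}, the numerator is at least $c|P_i(x'-v)|$ on a set of $\pi_i$-measure at least $|\mu_i|/2$. With \eqref{eq:hupper} this yields $|P_i(x'-v)|\leq C\ell_i(1-z'+1/q)$. Adding $(1-z')P_iv$ and using the symmetry of $K$, we obtain
\begin{equation}\label{eq:sharp}
|P_i(x-zv)|\leq C\ell_i\,(1-|z|+1/q)\qquad\text{for all }x\in\partial K.
\end{equation}

\smallskip
{\em Step 3: the inradius.} We have $h\geq\max\{r,|\ip vu|\}$, so \eqref{eq:smallball} implies
\[
\int\frac{\diff\mu_i}{h}\leq\int_r^\infty\min\left\{1,\frac{Ct}{\ell_i}\right\}\frac{\diff t}{t^2}
\leq\frac C{\ell_i}\log\left(2+\frac{\ell_i}r\right)\leq\frac C\ell\log\left(2+\frac\ell r\right).
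\]
Comparison with \eqref{eq:lower} shows $\ell/r\leq Cq^n\log(2+\ell/r)$. Thus $\ell/r\leq q^{n+1}$ for large $q$, and $\int h^{-1}\diff\mu\leq C\ell^{-1}\log q$. Splitting $\partial K$ according to \eqref{eq:tail}, we find
\begin{equation}\label{eq:error}
\int\frac{1-|z|+1/q}{h}\diff\pi\leq\frac C\ell\left(\frac{\log q}{\sqrt q}+q^{2n+1}e^{-p/\sqrt q}\right)=\frac{o(1)}\ell.
\end{equation}

\smallskip
{\em Step 4: integration by parts.} Fix $i$ and let $a=P_iv/\ell_i^2\in L_i$. Then $\ip va=1$, and $|\ip xa-z|\leq C(1-|z|+1/q)$ by \eqref{eq:sharp}. So \eqref{eq:error} gives
\begin{equation}\label{eq:replace}
\int\frac zh\,u\diff\pi_i=\int\frac{\ip xa}h\,u\diff\pi_i+\frac{o(1)}\ell.
\end{equation}
For $\pi_i$-almost all $x$, the restriction of $h_K$ to $L_i$ is differentiable at $u$ and has gradient $P_ix$ there. Hence $\ip xa/h=\partial_a\log h_K(u)$. Write $\mu_i$ as the radial projection of $\varphi(u)\diff u$, where $\varphi\in C_c^\infty(L_i\setminus\{0\})$. Since $u\,\partial_a\log h_K(u)$ is homogeneous of degree zero,
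\begin{equation}\label{eq:parts}
\int\frac{\ip xa}h\,u\diff\pi_i=-\int_{L_i}\log h_K(u)\;\partial_a\big(\varphi(u)u\big)\diff u.
\end{equation}
On the other hand, $\ip{v+tw}{u}=\ip{v}{u+t\ip wu a}$ for $w\in\R^n$. Substitute $u+t\ip wu a$ as the new variable in $\int_{L_i}\log|\ip{v+tw}{u}|\,\varphi(u)\diff u$ and differentiate at $t=0$. This gives
\begin{equation}\label{eq:gradU}
\nabla U_{\mu_i}(v)=-\int_{L_i}\log|\ip vu|\;\partial_a\big(\varphi(u)u\big)\diff u.
\end{equation}
As $|a|=1/\ell_i$ and the density of $\mu_i$ is positive, the vectors \eqref{eq:parts} and \eqref{eq:gradU} differ by at most
\[
\frac C{\ell_i}\int\log\frac{h_K(u)}{|\ip vu|}\diff\mu_i(u).
\]
The integrand is non-negative and tends to zero in measure by \eqref{eq:needle}. It is bounded in $L^2(\mu_i)$ by \eqref{eq:hupper} and \eqref{eq:smallball}, so the integral is $o(1)$. Summing \eqref{eq:replace} over $i$ completes the proof.
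\end{proof}

\section{Potentials without critical points}
We now construct measures with property \eqref{eq:gradient}. The model for their potentials is the function
\[
H(y)=\sum_{i=1}^N\log d_i(y),
\]
which is smooth on $\R^m\setminus A$ and equals $-\infty$ on $A$. The gradient of $\log d_i$ is orthogonal to $A_i$, has length $1/d_i$, and satisfies
\begin{equation}\label{eq:euler}
\ip{y-a}{\nabla\log d_i(y)}=1\qquad\text{for all }a\in A_i.
\end{equation}

\begin{lemma}\label{lem:ends}
There are $c,R_0>0$ and a non-empty compact set $Q\subset\R^m\setminus A$ such that for $y\notin A$
\begin{align}
d(y)\,|\nabla H(y)+sy|&\geq c\qquad\text{if }|y|\geq R_0\text{ and }s\geq0,\label{eq:far}\\
d(y)\,|\nabla H(y)|&\geq c\qquad\text{if }y\notin Q.\label{eq:near}
\end{align}
\end{lemma}
\begin{proof}
Otherwise there is a sequence of pairs $(y,s)$ with $s\geq0$ and $d\,|\nabla H+sy|\to0$, such that either $|y|\to\infty$, or $y$ is bounded, $s=0$ and $d\to0$. If $d\geq c(1+|y|)$ along a subsequence, then $|y|\to\infty$, and \eqref{eq:euler} gives $\ip{y}{\nabla H+sy}\geq N-o(1)$, a contradiction. So $d=o(1+|y|)$.

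Passing to a subsequence, we may assume that $d_i/d$ is bounded for $i$ in a non-empty set $I$ and tends to infinity for all other $i$. Every limit point of $(y,1)/|(y,1)|$ is orthogonal to $L_I$. Hence $L_I\neq\R^n$ and $A_I\neq\emptyset$. The point $a\in A_I$ nearest to $y$ satisfies $|y-a|\leq C\max_{i\in I}d_i\leq Cd$, and so \eqref{eq:euler} gives $\ip{y-a}{\nabla H}=|I|+o(1)$. Consequently, along a subsequence, $d\,\nabla H$ tends to a non-zero vector orthogonal to $A_I$. This is a contradiction if $s=0$. It is also one if $|y|\to\infty$, because then the limit points of $y/|y|$ are parallel to $A_I$.
\end{proof}

We use Smale's $h$-cobordism theorem in its version for manifolds with boundary. Simply connected spaces are understood to be non-empty and connected.

\begin{theorem}[\cite{Smale}, see also \cite{Wall}]\label{thm:smale}
Let $W$ be a compact smooth cobordism of dimension at least $6$ between manifolds $W_a$ and $W_b$, possibly with boundary, and suppose that a product structure over $[a,b]$ is given near the lateral boundary of $W$. If $W$, $W_a$, $W_b$ are simply connected and $H_*(W,W_a;\mathbb Z)=0$, then the product structure on a smaller neighborhood of the lateral boundary extends to a diffeomorphism $W\cong W_a\times[a,b]$.
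\end{theorem}

\begin{proposition}\label{prop:cancel}
Under the assumptions of Theorem~\ref{thm:nonexistence} there is a function $\chi\in C_c^\infty(\R^m\setminus A)$ such that $H+\chi$ has no critical point in $\R^m\setminus A$.
\end{proposition}
\begin{proof}
If the $L_i$ do not span $\R^n$, then the $A_i$ have a common point, and $\chi=0$ works by \eqref{eq:euler}. So let $m\geq6$, let $A$ be contractible, and let no $A_i$ have codimension two.

By Lemma~\ref{lem:lines}, those $A_i$ which are hyperplanes have a common point $y_0$. They cut $\R^m$ into finitely many open convex cones $D$ with apex $y_0$. If there are no such hyperplanes, let $y_0=0$ and $D=\R^m$. We may treat each cone $D$ separately, and we may assume $R_0>|y_0|$. Note that $A\cap D$ has codimension at least three.

Choose $a<\min_QH$ and $b>\max\{H(y):y\in Q\text{ or }|y|\leq R_0\}$, and put
\[
W=D\cap\{a\leq H\leq b\},\qquad W_a=D\cap\{H=a\},\qquad W_b=D\cap\{H=b\}.
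\]
Outside $A\cup Q$ consider the vector field $X=\nabla H/|\nabla H|^2$. Along its flow lines $H$ increases with unit speed, and by \eqref{eq:near}
\begin{equation}\label{eq:speed}
|X|\leq Cd\leq C\min\{1+|y|,\,e^{H/N}\}.
\end{equation}
So the flow identifies $D\cap\{-\infty<H\leq a\}$ with $W_a\times(-\infty,a]$ and $D\cap\{H\geq b\}$ with $W_b\times[b,\infty)$. In particular, $W$ is a deformation retract of $D\setminus A$. By general position, removing finitely many flats of codimension at least three from a simply connected open set leaves it simply connected. Thus $W$ is simply connected.

\smallskip
{\em The lower level.} By \eqref{eq:speed}, the backward flow line from a point $y$ with $-\infty<H(y)<a$ has length at most $Ce^{H(y)/N}$. Hence these lines converge uniformly to points of $A$, and they define a strong deformation retraction of $\overline D\cap\{H<a\}$ onto $\overline D\cap A$. Since $\partial D\subseteq A$, the nearest point map of $\overline D$ retracts $A$ onto $\overline D\cap A$. Therefore $\overline D\cap\{H<a\}$ is contractible. It is a topological manifold with boundary, and so its interior $O=D\cap\{H<a\}$ is contractible too. It follows that $W_a\simeq O\setminus A$ is simply connected and, by excision, that
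\[
H_*(W,W_a)\cong H_*(D\setminus A,O\setminus A)\cong H_*(D,O)=0.
\]

\smallskip
{\em The upper level.} Let $E=D\cap\{|y|>R_0\}$. Projection from $y_0$ shows that $E$ is homotopy equivalent to $\Sph^{m-1}$ or to a convex open subset of it. So $E\setminus A$ is simply connected. On this set let
\[
Z=\nabla H+sy,\qquad s=\max\{0,-\ip{\nabla H}{y}/|y|^2\}.
\]
This field is locally Lipschitz, $\ip Zy\geq0$ and $\ip Z{\nabla H}=|Z|^2$. By \eqref{eq:far}, $Z/|Z|^2$ grows at most linearly. Its flow does not decrease $|y|$ and increases $H$ with unit speed. Hence it provides a deformation retraction of $E\setminus A$ onto $D\cap\{H\geq b\}$, and $W_b$ is simply connected.

\smallskip
{\em Reduction to a compact cobordism.} $W_a$ is a semialgebraic submanifold and a closed subset of $\R^m$. The proper function $|y|^2$ has only finitely many critical values on it, by the semialgebraic Sard theorem \cite{BCR}. So for large $\rho$ the set $\Sigma=W_a\cap\{|y|=\rho\}$ is a compact manifold, and $W_a\cap\{|y|\geq\rho\}\cong\Sigma\times[\rho,\infty)$.

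By \eqref{eq:speed}, $1+|y|$ changes by at most a fixed factor along a flow line of $X$ in $W\setminus Q$. Thus for large $\rho$ the lines starting in $W_a\cap\{|y|>\rho-1\}$ miss $Q$ and reach $W_b$. For the same reason, the lines starting in $W_a\cap\{|y|>\rho\}$ cover all of $W$ except a compact set $W'$. This set is a cobordism between $W'\cap W_a$ and $W'\cap W_b$, and the flow gives a product structure with height function $H$ near its lateral boundary. Since $W$ is obtained from $W'$ by attaching the collar $\Sigma\times[\rho,\infty)\times[a,b]$, the homotopy types are unchanged, and Theorem~\ref{thm:smale} applies to $W'$.

The resulting height function $W'\to[a,b]$ has no critical points and coincides with $H$ near the lateral boundary. By the uniqueness of collars we can arrange that it coincides with $H$ near all of $\partial W'$. Its difference from $H$, extended by zero, is the required function $\chi$ on $D$.
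\end{proof}

It remains to realize $H+\chi$, up to a harmless error, as the potential of a positive measure.

\begin{proposition}\label{prop:measure}
Under the assumptions of Theorem~\ref{thm:nonexistence} there is an $\LL$-smooth probability measure satisfying \eqref{eq:gradient}.
\end{proposition}
\begin{proof}
Write $u=(u',u_n)\in\R^m\times\R$, and let $1\leq i\leq N$. The map $u\mapsto u'$ is an isomorphism from $L_i$ onto the normal space of $A_i$, and $\ip{(y,1)}{u}=\ip{y-a}{u'}$ for $u\in L_i$ and $a\in A_i$. Let $\mu_i$ be the radial projection of the probability measure on $\{u\in L_i:|u'|=1\}$ under which $u'$ is uniformly distributed. Then $U_{\mu_i}(y,1)=\log d_i(y)+\mathrm{const}$.

Let $\sigma$ be the uniform probability measure on $\Sph^{n-1}$. By the Funk--Hecke formula (cf.~\cite{Groemer}), the operator $g\mapsto U_{g\sigma}$ multiplies spherical harmonics of even degree $k\geq2$ by
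\[
(-1)^{k/2-1}\,\frac{\Gamma(k/2)\,\Gamma(n/2)}{2\,\Gamma((n+k)/2)}.
\]
These numbers are non-zero and of order $k^{-n/2}$. So the operator is bijective on the smooth even functions of mean zero. With $\chi$ from Proposition~\ref{prop:cancel}, the function $v\mapsto\chi(v'/v_n)$, extended by zero, is smooth and even on $\Sph^{n-1}$. Hence there is a smooth even function $g$ of mean zero such that $U_{g\sigma}$, which is homogeneous of degree zero, satisfies
\[
U_{g\sigma}(y,1)=\chi(y)+\mathrm{const}.
\]

To restore positivity we add a large measure whose potential is almost flat. For $R\geq1$ let $\sigma_R=S_*\sigma$ with $Su=(u',Ru_n)$. Its density with respect to $\sigma$ is $R^{-1}|S^{-1}u|^{-n}\geq R^{-1}$, and $U_{\sigma_R}(y,1)=\frac12\log(R^2+|y|^2)+\mathrm{const}$. Fix $M>\max|g|$ and put
\[
\mu_0=g\sigma+MR\,\sigma_R.
\]
Then $\mu=\mu_0+\dots+\mu_N$ is $\LL$-smooth, and
\[
\nabla_yU_\mu(y,1)=\nabla(H+\chi)(y)+sy,\qquad 0<s=\frac{MR}{R^2+|y|^2}\leq\frac MR.
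\]
Choose $R_1\geq R_0$ such that $\chi$ is supported in $\{|y|<R_1\}$. For $|y|\geq R_1$, the bound required in \eqref{eq:gradient} is \eqref{eq:far}. For $|y|\leq R_1$, the function $d\,|\nabla(H+\chi)|$ has a positive lower bound by \eqref{eq:near} and Proposition~\ref{prop:cancel}, whereas $d\,s|y|\leq C/R$. Thus \eqref{eq:gradient} holds if $R$ is large, and it is preserved when we divide $\mu$ by $|\mu|$.
\end{proof}

\section{Proof of Theorem~\ref{thm:nonexistence}}
The next lemma allows us to pass from $T_0$ to an invertible map. It will also serve as the Palais--Smale condition in Section 6. By $\|\cdot\|$ we mean the total variation norm.

\begin{lemma}\label{lem:compact}
Let $\mu$ be an even probability measure, and let $q_j\to q>n$, $T_j\to T\neq0$ and $K_j\in\Ken$ satisfy $\|\ncura_{q_j}(K_j,T_j)-\mu\|\to0$. Assume that for $\mu^{\otimes n}$-almost every basis $(u_1,\dots,u_n)$ no vector $u_i^*$ of the dual basis lies in $\ker T$. Then $\mu=\ncura_q(K,T)$ for some $K\in\Ken$, or $\mu$ is critical for $q$.
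\end{lemma}
\begin{proof}
We pass to subsequences freely and write $h_j=h_{K_j}$. First we compare the $K_j$ with parallelotopes whose normals do not depend on $j$. Let
\[
G_j(u_1,\dots,u_n)=\frac{\vol(K_j)\,|\det(u_1,\dots,u_n)|}{h_j(u_1)\cdots h_j(u_n)}.
\]
This expression is unchanged if $K_j$ is replaced by $SK_j$ and each $u_i$ by a positive multiple of $S^{-t}u_i$. By John's theorem there are $S_j$ with $B_n\subseteq S_jK_j\subseteq\sqrt nB_n$. We may assume that these bodies and the maps $T_jS_j^{-1}$, scaled to norm one, converge. By \eqref{eq:linear} and weak continuity, the measures $(S_j^{-t})_*\mu$ then converge weakly to a measure of the form $\ncura_q(K',T')$, which is not concentrated on a hyperplane. Hence $\liminf\mu^{\otimes n}\{G_j>c\}>0$ for some $c>0$. The tuples lying in infinitely many of the sets $\{G_j>c\}$ therefore have positive measure. So we may fix a basis with $G_j(u_1,\dots,u_n)>c$ for all $j$ and $Tu_i^*\neq0$ for all $i$.

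Now scale $K_j$ so that $\max_ih_j(u_i)=1$, and redefine
\[
S_jx=\big(\ip{x}{u_i}/h_j(u_i)\big)_{i=1}^n.
\]
The bodies $S_jK_j$ lie in $[-1,1]^n$ and have volume greater than $c$, so we may assume $S_jK_j\to K'\in\Ken$. We may also assume that all ratios $h_j(u_i)/h_j(u_l)$ converge in $[0,\infty]$. If no $h_j(u_i)$ tends to zero, then $K_j$ converges to a body $K\in\Ken$, and $\mu=\ncura_q(K,T)$.

Otherwise, number the basis so that $h_j(u_i)/\min_lh_j(u_l)$ is bounded exactly for $i\leq k$. Then $1\leq k<n$. Put $L=\lin\{u_1,\dots,u_k\}$ and split $\R^n=\R^k\times\R^{n-k}$. The maps
\[
T_jS_j^{-1}x=\sum_ix_i\,h_j(u_i)\,T_ju_i^*
\]
converge to a non-zero map $T'$ which vanishes on $\R^k$, and $(S_j^{-t})_*\mu$ converges weakly to $\mu'=\ncura_q(K',T')$.

We have $S_j^{-t}u_i=h_j(u_i)e_i$. Thus suitable multiples of $S_j^{-t}|_L$ converge to an isomorphism $L\to\R^k$, while for $u\notin L$ the directions of $S_j^{-t}u$ approach $\R^{n-k}$. So $\mu'$ is concentrated on $\R^k\cup\R^{n-k}$, and its restriction to $\R^k$ is a linear image of the restriction of $\mu$ to $L$. A convex body is the intersection of its supporting half-spaces with normals in the support of its surface area measure. Hence $K'=K'_1\times K'_2$ with $K_1'\subset\R^k$ and $K_2'\subset\R^{n-k}$. The weight $|T'x|^p$ depends only on the second factor, and so \eqref{eq:pi} shows that the restriction of $\mu'$ to $\R^k$ is $k/q$ times the normalized cone-volume measure of $K_1'$.

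It follows that $q\mu(L)=k$ and, by Theorem~\ref{thm:BLYZ}, that $q\mu(M)\leq\dim M$ for all subspaces $M\subseteq L$. Thus $L$ contains a heavy subspace, and this subspace gives equality in \eqref{eq:heavy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonexistence}]
All $\LL$-smooth measures have the same null sets; let $\lambda$ be one of them. By Fubini's theorem, almost every $e\in\Sph^{n-1}$ satisfies $e\notin\lin\{u_1,\dots,u_{n-1}\}$ for $\lambda^{\otimes(n-1)}$-almost all tuples. Choose generic coordinates in which $e_n$ has this property. Then every $\LL$-smooth measure satisfies the assumption on dual bases in Lemma~\ref{lem:compact} for $T=T_0$.

Let $\mu$ be the measure from Proposition~\ref{prop:measure}. A proper subspace has positive mass exactly if it contains a member of $\LL$, and its mass is at most $1-|\mu_0|$. This gives (1) for all large $q$.

Fix a large $q$, so that also Proposition~\ref{prop:obstruction} applies, and let $T_j$ be the diagonal map with entries $1/j,\dots,1/j,1$. If for each $j$ we had $\mu=\ncura_q(K_j,T_j)$ with some $K_j\in\Ken$, then Lemma~\ref{lem:compact} would give $\mu=\ncura_q(K,T_0)$, which is impossible. So for some $j$ there is no such body. By \eqref{eq:linear}, $(T_j^{-t})_*\mu$ is then not of the form $\ncura_q(K,\Id)$, and this is (2).
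\end{proof}

\section{Proofs of Theorems~\ref{thm:existence} and~\ref{thm:main}}
Let $\mu$ be an even probability measure with $\LL_q(\mu)=\{L_1,\dots,L_N\}$, where now $N=0$ is allowed. Following \cite{HLYZ}, we consider the scale invariant functional
\[
F(K)=\frac1q\log V_q(K,\Id)-\int\log h_K\diff\mu,\qquad K\in\Ken.
\]
Let $R(K)=\max_{x\in K}|x|$, attained at $x_0$. On the subset $\frac34x_0+\frac14K$ of $K$ we have $|x|\geq R(K)/2$. Hence
\begin{equation}\label{eq:size}
c\,\vol(K)R(K)^p\leq V_q(K,\Id)\leq\vol(K)R(K)^p.
\end{equation}
The relative width of $K$ along $L_i$ is $w_i(K)=R(P_iK)/R(K)$. The next lemma says that $F$ can be large only if one of these widths is small. Its proof adapts the entropy estimate of \cite{BLYZ}.

\begin{lemma}\label{lem:bounded}
For every $\eta>0$, $F$ is bounded above on the set of all $K\in\Ken$ with $w_i(K)\geq\eta$ for $i=1,\dots,N$.
\end{lemma}
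\begin{proof}
If not, John's theorem gives ellipsoids $E_j$ with $F(E_j)\to\infty$ and $w_i(E_j)\geq\eta/\sqrt n$. Let $a_1\leq\dots\leq a_n=1$ be the semi-axes of $E_j$. We may assume that the corresponding unit vectors converge, that $a_1,\dots,a_l\to0$, and that $a_{l+1}\geq c$, where $0\leq l<n$. Let $M_k$ be the span of the first $k$ limit vectors. The bound on the $w_i$ shows that $M_l$ contains no heavy subspace, so $\mu(M_k)<k/q$ for $1\leq k\leq l$. Choose $\delta\in(0,1/2)$ such that the increasing sets
\[
\Omega_k=\{u\in\Sph^{n-1}:\dist(u,M_k)\leq2\delta\},\qquad 0\leq k\leq l,
\]
satisfy $\mu(\Omega_k)\leq k/q$. For large $j$ we have $h_{E_j}\geq\delta a_{k+1}$ outside $\Omega_k$. Therefore
\[
-\int\log h_{E_j}\diff\mu\leq C+\sum_{k=1}^l\mu(\Omega_k)\log\frac{a_{k+1}}{a_k}\leq C-\frac1q\sum_{k=1}^l\log a_k.
\]
By \eqref{eq:size}, $F(E_j)$ is bounded above, a contradiction.
\end{proof}

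\begin{proof}[Proof of Theorem~\ref{thm:existence}]
Suppose that the non-critical probability measure $\mu$ admits no solution. We show that $\Delta=\Delta(\LL_q(\mu))$ is contractible. By Lemma~\ref{lem:compact} there is an $\varepsilon>0$ with
\begin{equation}\label{eq:gap}
\|\ncura_q(K,\Id)-\mu\|>\varepsilon\qquad\text{for all }K\in\Ken.
\end{equation}
Let $\mathcal X$ be the Banach space of even continuous functions on $\Sph^{n-1}$. For $f\in\mathcal X$ put
\begin{gather*}
[f]=\{x:\ip xu\leq e^{f(u)}\text{ for all }u\in\Sph^{n-1}\},\\
\Phi(f)=\frac1q\log V_q([f],\Id)-\int f\diff\mu.
\end{gather*}
The body $[f]$ depends continuously on $f$, and $\Phi$ is Lipschitz. Moreover, $\Phi(f)\leq F([f])$ and $\Phi(\log h_K)=F(K)$. The variational formula \cite[Theorem 4.5]{HLYZ} states that the derivative of $\Phi$ at $f$ in a direction $g\in\mathcal X$ is
\[
\Phi'(f)g=\int g\diff\big(\ncura_q([f],\Id)-\mu\big).
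\]
By \eqref{eq:gap}, for each $f$ there is a $g$ of norm one with $\Phi'(f)g>\varepsilon$. By weak continuity this inequality persists near $f$. A partition of unity thus yields a locally Lipschitz vector field $Y$ on $\mathcal X$ of norm at most one with $\Phi'(f)Y(f)\geq\varepsilon$. Its flow $\phi_t$ exists for all times and satisfies
\begin{equation}\label{eq:flow}
\Phi(\phi_tf)\geq\Phi(f)+\varepsilon t,\qquad t\geq0.
\end{equation}
In particular $F$ is unbounded, and so $N\geq1$ by Lemma~\ref{lem:bounded}.

Choose $\eta>0$ so small that
\begin{enumerate}
\item[(a)] if $L_I=\R^n$, then $\max_{i\in I}|P_ix|\geq\eta|x|$ for all $x$;
\item[(b)] if $L_i\not\subseteq L_I$, then $L_i$ contains a unit vector at distance at least $\eta$ from $L_I$.
\end{enumerate}
By (a), $J(K)=\{i:w_i(K)<\eta\}$ is a face of $\Delta$ for each $K\in\Ken$. By Lemma~\ref{lem:bounded} there is a level $\beta$ such that $J([f])\neq\emptyset$ on $\mathcal X_\beta=\{\Phi\geq\beta\}$. Taking barycentric coordinates proportional to $\max\{0,\eta-w_i([f])\}$, we obtain a continuous map $\Psi\colon\mathcal X_\beta\to\Delta$.

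To define a map in the other direction, write a point $\xi\in\Delta$ as a convex combination, with coefficients $t_1,\dots,t_r$, of the barycenters of non-empty faces $I_1\subset\dots\subset I_r$. For $\tau>0$ let
\[
E_\xi=\exp\Big(-\tau\sum_kt_kP_{I_k}\Big)B_n,\qquad\Theta(\xi)=\log h_{E_\xi}.
\]
Then $\Theta\colon\Delta\to\mathcal X$ is continuous. The subspaces $L_{I_k}$ are nested and proper. Hence $R(E_\xi)=1$, and for a unit vector $u$ the number $-\log h_{E_\xi}(u)$ is at least $\tau$ times the sum of the $t_k$ with $u\in L_{I_k}$. By \eqref{eq:size},
\[
F(E_\xi)\geq\tau\sum_kt_k\left(\mu(L_{I_k})-\frac{\dim L_{I_k}}q\right)-C.
\]
In view of Lemma~\ref{lem:heavy} we can fix $\tau$ so that $\Theta(\Delta)\subseteq\mathcal X_\beta$.

Since $h_{E_\xi}(u)\geq\dist(u,L_{I_r})$, condition (b) shows that $J(E_\xi)$ is contained in the face $\{i:L_i\subseteq L_{I_r}\}$. This face also contains $\xi$. So $\Psi\circ\Theta$ is homotopic to the identity of $\Delta$ along segments. On the other hand, \eqref{eq:flow} shows that $\Theta$ is homotopic to $\phi_t\circ\Theta$ within $\mathcal X_\beta$. For large $t$ the homotopy $\phi_t(s\Theta)$, $0\leq s\leq1$, takes values in $\mathcal X_\beta$ as well, and it joins $\phi_t\circ\Theta$ to a constant map. Hence the identity of $\Delta$ is null-homotopic.
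\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Linear images of $\LL$ have the same complex. So if $\Delta(\LL)$ is not contractible, then $\LL$ forces solvability by Theorem~\ref{thm:existence}. Let $\Delta(\LL)$ be contractible. It suffices to check that Theorem~\ref{thm:nonexistence} applies, and this is clear for $n\geq7$. For $n\leq4$ every member of $\LL$ is, by assumption, a line or a hyperplane. Suppose that the members span $\R^n$. Then there are at least two of them, and by Lemma~\ref{lem:lines} they are not all lines. But a hyperplane is an isolated vertex of $\Delta(\LL)$, which contradicts contractibility.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:undecidable}]
As a consequence of Novikov's theorem, no algorithm decides whether a finite simplicial complex $\Sigma$ of dimension at most $5$ is contractible \cite[Appendix A]{Tancer}. Label the vertices of $\Sigma$ by distinct integers, and for a face $\alpha$ let
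\[
M_\alpha=\lin\{(1,t,\dots,t^{n-1}):t\in\alpha\}.
\]
Any $12$ of these vectors are linearly independent, so $M_\alpha\cap M_{\alpha'}=M_{\alpha\cap\alpha'}$ for all faces $\alpha,\alpha'$. Hence the rational subspaces $M_\alpha^\perp$, where $\alpha$ runs over the maximal faces, form a pattern $\LL$ whose members have dimension at least $6$. A subfamily fails to span $\R^n$ exactly if the corresponding faces have a common vertex. Thus $\Delta(\LL)$ is the nerve of the cover of $\Sigma$ by its maximal faces, and it is homotopy equivalent to $\Sigma$. By Theorem~\ref{thm:main}, $\LL$ forces solvability if and only if $\Sigma$ is not contractible.
\end{proof}

\section{The case $n=2$}
In the plane we can approach a critical index from above and determine when the corresponding solutions degenerate.

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
Let $|\mu|=1$. In the exceptional case one line has mass $(q-1)/q$, and there is no solution by Theorem~\ref{thm:HP}.

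Conversely, suppose that there is no solution. Choose $q_j>q$ with $q_j\to q$ such that $\mu$ is not critical for $q_j$ and $\LL_{q_j}(\mu)=\LL_q(\mu)$. This is possible, since the masses of lines can accumulate only at zero. The complex is a finite set which is not a single point, so Theorem~\ref{thm:existence} gives bodies $K_j$ with $\ncura_{q_j}(K_j,\Id)=\mu$.

These bodies must degenerate as described in the proof of Lemma~\ref{lem:compact}. Hence, after passing to a subsequence and scaling, there are orthonormal coordinates $x=(y,z)$ with the following properties. The line $L=\lin e_1$ has mass $1/q$, the numbers $\delta_j=h_{K_j}(e_1)$ tend to zero, and the images of $K_j$ under $(y,z)\mapsto(y/\delta_j,z)$ converge to $[-1,1]^2$.

Let the upper boundary arc of $K_j$ be the graph of the concave function $g_j$ on $(-\delta_j,\delta_j)$. With $p_j=q_j-2$ and right derivatives, put
\[
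s_j(t)=-g_j'(\delta_jt),\qquad\omega_j(t)=|(\delta_jt,g_j(\delta_jt))|^{p_j},\qquad |t|<1.
\]
The functions $s_j$ are non-decreasing, and the $\omega_j$ are uniformly bounded and tend to $1$ pointwise. The divergence theorem for the field $(y|x|^{p_j},0)$ gives
\[
2\delta_j^2\int_{-1}^1t\,s_j\,\omega_j\diff t=\big(1-q_j\mu(L)\big)V_{q_j}(K_j,\Id)+p_j\int_{K_j}y^2|x|^{p_j-2}\diff x.
\]
The first term on the right is negative. The second is $o(\delta_j^2)$, because $p_j\geq q-2>0$ and the $K_j$ are uniformly bounded with area tending to zero. Thus
\begin{equation}\label{eq:slope}
\limsup_{j\to\infty}\int_{-1}^1t\,s_j(t)\,\omega_j(t)\diff t\leq0.
\end{equation}

The measure \eqref{eq:pi} gives the upper arc the mass $(1-1/q)/2$. This is also the mass of the upper side of the limit square for the weight $|z|^{q-2}$. By \eqref{eq:cone}, the normalized distribution $\lambda_j$ of $t=y/\delta_j$ on the upper arc therefore tends weakly to the uniform distribution on $(-1,1)$. The outer normal on this arc is proportional to $(s_j,1)$. So $s_j$ maps $\lambda_j$ to a probability measure $\kappa$ on $\R$ which does not depend on $j$, namely the distribution of $u_1/u_2$ under $\mu$ conditioned on $u_2>0$. It follows that the monotone functions $s_j$ are uniformly bounded on compact subsets of $(-1,1)$. By Helly's selection theorem we may assume that they converge pointwise to a function $s$.

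Now $s_j(0)\int t\,\omega_j\diff t\to0$ and $t(s_j(t)-s_j(0))\geq0$. Fatou's lemma and \eqref{eq:slope} give $\int t(s(t)-s(0))\diff t\leq0$, and so $s$ is constant. Hence $\kappa$ is a point mass, which means that $\mu$ is concentrated on $L$ and one further line.
\end{proof}

\end{document}
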